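\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\M}{\mathrm M}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\one}{\mathbf 1}

\title[Rotational invariance of monomer correlations]{Rotational invariance of monomer correlations on the anisotropic cubic lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Monomers in a sea of dimers on the cubic lattice are expected to interact by Coulomb's law. We prove this, in every dimension at least three, in the limit where the horizontal dimers have small weight. No lattice symmetry exchanges the vertical direction with a horizontal one, yet after one rescaling of the vertical axis the correlation is asymptotically rotationally invariant. This limit of the dimer model is the ground state of the spin $1/2$ quantum XY model, that is, of hard-core bosons at half filling. In that language we prove that the transverse two-point function has a Lorentz invariant scaling limit, carried by a single phonon branch $E=c|p|$.
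\end{abstract}

\maketitle

\section{Introduction}

Call the vertices of the lattice $\Z^{d+1}$ \emph{monomers}, and give a monomer the \emph{charge} $+1$ or $-1$ according as the sum of its coordinates is even or odd. Two adjacent monomers form a \emph{dimer}. The correlation of a set of monomers measures how their removal changes the weighted count of dimer coverings.

In the plane, Fisher and Stephenson \cite{FS} conjectured that the correlation of two distant monomers is rotationally invariant. Ciucu \cite{C1} proved the analogous statement for two quadromers on the hexagonal lattice, and then showed that large families of holes obey the laws of two dimensional electrostatics \cite{C2}. Dub\'edat \cite{D} proved the original conjecture. All these proofs rest on determinants, which are available because the lattice is planar.

The natural next question is whether dimers also produce the electrostatics of three dimensional space. Huse, Krauth, Moessner and Sondhi \cite{HKMS} predicted that they do: monomers on the cubic lattice should be subject to an inverse square force. Taggi \cite{T} proved that their correlation does not decay to zero (see also \cite{KTW}). The force is the next term of the asymptotics.

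We determine this term for a strongly anisotropic choice of weights. Call the last coordinate direction \emph{vertical}. On the torus $T=(\Z/2L\Z)^d\times\Z/2L'\Z$, give weight $1$ to the vertical dimers, weight $\epsilon$ to the horizontal dimers, and weight $\epsilon h$ to each monomer left uncovered. Denote by $\M$ the weighted count of all collections of disjoint dimers. Draw the vertex $(x,k)$ at height $\epsilon k/2$.

Given points $\xi_j=(x_j,t_j)\in\Z^d\times\R$ and signs $q_j$, $j=1,\dots,n$, let $S$ consist, for each $j$, of a monomer of charge $q_j$ drawn within $\epsilon$ of $\xi_j$. We define the \emph{correlation} of these monomers by
\begin{equation}\label{def}
\omega(\xi_1^{q_1},\dots,\xi_n^{q_n}):=\lim_{h\downarrow0}\ \lim_{L\to\infty}\ \lim_{\epsilon\downarrow0}\ \lim_{L'\to\infty}\frac{\M(T\setminus S)}{\M(T)}.
\end{equation}
The uncovered monomers disappear as $h\downarrow0$; they serve to define $\omega$ for sets that are not neutral. The limits exist for $n\le2$. For larger $n$, the limit in $h$ is taken along any sequence for which the states of Section 3 converge.

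Our main result is the following. For $c>0$ and $\xi=(x,t)$, put $|\xi|_c=(|x|^2+c^2t^2)^{1/2}$.

\begin{theorem}\label{main}
Let $d\ge2$. There are positive constants $m$, $c$ and $K$, depending only on $d$, with the following property. If $R\to\infty$ and $\xi_1/R,\dots,\xi_n/R$ approach points no two of which are on the same vertical line, then
\begin{equation}\label{coulomb}
\omega(\xi_1^{q_1},\dots,\xi_n^{q_n})=m^n\exp\Bigl(-K\sum_{i<j}\frac{q_iq_j}{|\xi_i-\xi_j|_c^{\,d-1}}+o(R^{1-d})\Bigr).
\end{equation}
\end{theorem}

The sum in \eqref{coulomb} is the electrostatic energy of the charges $q_j$ in $\R^{d+1}$. For $d=2$ it gives the inverse square law and the superposition principle.

Just as a lozenge tiling is encoded by paths of rhombi, a dimer covering of $\Z^{d+1}$ is encoded by non-intersecting paths. In the limit \eqref{def} these are the world lines of hard-core bosons on $\Z^d$, with Hamiltonian
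\begin{equation}\label{ham}
H=-\frac12\sum_{\{x,y\}:\,|x-y|=1}(X_xX_y+Y_xY_y)-h\sum_xX_x ,
\end{equation}
where $X_x,Y_x,Z_x$ are the Pauli matrices at $x$. Let $\Omega$ be the infinite volume ground state obtained as $h\downarrow0$, and normalize $H$ so that $H\Omega=0$. The transverse two-point function and its spectral measure $\nu$ are defined by
\begin{equation}\label{spec}
G(x,t):=\la\Omega,Y_xe^{-|t|H}Y_0\Omega\ra=\int e^{-E|t|+ip\cdot x}\,\nu(dE,dp).
\end{equation}

\begin{theorem}\label{xy}
Let $d\ge2$. As $|x|\to\infty$ with $t=O(|x|)$, we have
\[
G(x,t)\sim 4m^2K\,(|x|^2+c^2t^2)^{-(d-1)/2}.
\]
Furthermore, there is a constant $w>0$ such that for every continuous compactly supported $\phi$,
\[
\lim_{R\to\infty}R^{d-1}\int\phi(RE,Rp)\,\nu(dE,dp)=\int_{\R^d}\phi(c|p|,p)\,\frac{w}{2c|p|}\,\frac{dp}{(2\pi)^d}.
\]
\end{theorem}

These are the predictions of spin-wave theory, for a model that has no small parameter. Long range order and the infrared upper bound for \eqref{ham} are due to Dyson, Lieb and Simon \cite{DLS} and Kennedy, Lieb and Shastry \cite{KLS}, and we use both. Rotational invariance of two-point functions was recently obtained by Qiu \cite{Q} for classical spin models on the cubic lattice. In our case the vertical axis is continuous and the others are discrete, and the constant $c$ is produced by the proof.

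The proof has two independent parts. In Sections 4 and 5 we show that the Fourier transform of $G$ has a scaling limit $\Gamma$, which is homogeneous and nonzero. In Sections 6 and 7 we show that a dilute gas of uncovered monomers screens $\Gamma$ exactly as in Debye--H\"uckel theory, replacing it by $\Gamma/(1+\Gamma)$. The screened correlation is positive, and this forces $1/\Gamma$ to be a quadratic form. The estimate that links the screened system to the unscreened one is a zero-free region for the matching polynomial (Lemma \ref{gap}).

\begin{remark}
We do not treat the exactly vertical direction, nor a fixed $\epsilon>0$. The limit $\epsilon\downarrow0$ is essential in Section 4, which uses the finite speed of propagation of the dynamics generated by \eqref{ham}. The constants $m$, $c$ and $K$ are not explicit.
\end{remark}

\section{Inequalities for monomers on a bipartite graph}

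Consider a finite bipartite graph with charges $q_x=\pm1$ and edge weights $w_{xy}\ge0$. Let $\M(z)$ be the weighted count of its matchings, an uncovered vertex $x$ having weight (or \emph{activity}) $z_x$. Subscripts on $\M$ denote partial derivatives, so $\M_S$ is the count for the graph with $S$ removed.

By the theorem of Heilmann and Lieb \cite{HL}, $\M(z)\ne0$ if all $z_x$ have positive real part. Replacing each $z_x$ by $i^{q_x}z_x$ multiplies $\M$ by a constant. Therefore $\M$ is \emph{stable} in the variables $q_xz_x$: it does not vanish when they all have positive imaginary part. Put
\[
\omega(x)=\partial_x\log\M,\qquad g(x,y)=-q_xq_y\,\partial_x\partial_y\log\M .
\]
In particular $g(x,x)=\omega(x)^2$. Part (a) of the next lemma goes back to \cite{HL}.

\begin{lemma}\label{three}
Let $z$ be real, of arbitrary signs, with $\M(z)\neq0$. Then:

{\rm(a)} $g(x,y)\ge0$.

{\rm(b)} $|\partial_ug(x,y)|\le2\sqrt{g(x,y)g(x,u)g(u,y)}$ for distinct $x,y,u$.

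{\rm(c)} If $w_{xx'}=1$ and $\omega(x),\omega(x')>0$, then $g(x',y)\le4\,\omega(x)^{-2}g(x,y)$ for all $y$.
\end{lemma}

\begin{proof}
Let $\Delta_{xy}=q_xq_y(\M_x\M_y-\M\M_{xy})=\M^2g(x,y)$, and let $\Delta^x$ be the same expression for the graph with $x$ removed. The recurrence $\M=z_x\M_x+\sum_uw_{xu}\M_{xu}$ gives
\begin{equation}\label{rec}
\Delta_{xy}=\sum_uw_{xu}\Delta^x_{uy}\quad(x\ne y),\qquad\Delta_{yy}=\M_y^2 ,
\end{equation}
and (a) follows by induction.

Increasing $z_u$ by $t$ adds $\log(1+t\omega(u))$ to $\log\M$. With $\sigma=t/(1+t\omega(u))$, it therefore changes $g(x,y)$ into
\begin{equation}\label{quad}
g(x,y)+\sigma\,\partial_ug(x,y)+\sigma^2g(x,u)g(u,y).
\end{equation}
By (a) this is nonnegative for all real $\sigma$, which proves (b).

For (c), note that \eqref{rec} gives $g(x,x')\ge(\M_{xx'}/\M)^2=(g(x,x')+\omega(x)\omega(x'))^2$. Hence $\omega(x)^2\omega(x')^2\le g(x,x')\le1$, which settles the cases $y=x$ and $y=x'$. For other $y$, apply \eqref{quad} to $g(x',y)$ with $u=x$ and $\sigma=1/\omega(x)$. This corresponds to $t=\infty$, that is, to removing $x$. By (b) and \eqref{rec},
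\[
\Bigl(\sqrt{g(x',y)}-\frac{\sqrt{g(x,x')g(x,y)}}{\omega(x)}\Bigr)^2\le\frac{\Delta^x_{x'y}}{\M_x^2}\le\frac{g(x,y)}{\omega(x)^2},
\]
and (c) follows.
\end{proof}

The mixed derivatives of $\log\M$ are the \emph{cumulants} of the monomers. Write $g(x,F)=\sum_{u\in F}g(x,u)$.

\begin{lemma}\label{cum}
Let $F$ be a nonempty set not containing the distinct vertices $x$ and $y$. Suppose $|\M_S/\M|\le2$ for all $S\subset F\cup\{x,y\}$. Then, with $C$ depending only on $|F|$,
\[
|\partial_F\partial_x\partial_y\log\M|\le C\sqrt{g(x,y)g(x,F)g(y,F)}+Cg(x,F)g(y,F).
\]
\end{lemma}

\begin{proof}
Let the activities on $F$ vary in a real cube centered at $z$, whose side is a small constant. On it $\M/\M(z)$ stays near $1$, and $g$ stays bounded on $F\times F$. Lemma \ref{three}(b) says that $|\partial_u\sqrt{g(x,y)}|\le\sqrt{g(x,u)g(u,y)}$, and this holds with equality when $u=y$. By Gronwall's inequality, $g(x,F)$ and $g(y,F)$ grow at most by a constant factor on the cube. Therefore $\sqrt{g(x,y)}$ changes by at most $C\sqrt{g(x,F)g(y,F)}$.

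Let $g_0$ be the value of $g(x,y)$ at the center. Then $(\Delta_{xy}-g_0\M^2)/\M(z)^2$ is a polynomial of bounded degree which satisfies the asserted bound on the cube. Hence so do its coefficients, and so do the derivatives of $g(x,y)$ at the center.
\end{proof}

The next lemma goes beyond the half plane of \cite{HL}. The idea is that, by Lemma \ref{three}(c), a negative activity on one vertex does no more harm than a comparable positive activity on its neighbor.

\begin{lemma}\label{gap}
For each $m>0$ there is $c_0>0$ with the following property. Let $z$ be positive. Let $U$ be a union of disjoint edges of weight $1$, and let $\eta$ be a positive function on $U$ which is constant on each of these edges. Suppose that
\[
m/2\le\omega(x)\le1\quad\text{and}\quad\sum_{y\in U}g(x,y)\eta(y)\le c_0\qquad\text{for all }x\in U.
\]
Then $\M(z+f)\ne0$ for all complex $f$ supported on $U$ with $|f|<\eta$.
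\end{lemma}

\begin{proof}
For $\alpha,\beta\ge0$, take $f=\alpha\eta$ on the positive vertices of $U$ and $f=-\beta\eta$ on the negative ones. A superscript $f$ means evaluation at $z+f$. For $x\in U$ put
\[
\phi_x(\alpha,\beta)=-q_x\log\frac{\omega^f(x)}{\omega(x)},\qquad\text{so that}\qquad\frac{\partial\phi_x}{\partial f_y}=q_y\frac{g^f(x,y)}{\omega^f(x)}.
\]
Let $A=4(2e/m)^2$. As long as $\M>0$ and all $|\phi_x|\le1$, Lemma \ref{three} gives $0\le\partial_\beta\phi_x\le A\,\partial_\alpha\phi_x$. On any triangle $\alpha+A\beta\le r$ where these conditions hold we thus have
\begin{equation}\label{comp}
0\le\phi_x(\alpha,\beta)\le\phi_x(\alpha+A\beta,0).
\end{equation}

For $\beta=0$, stability shows that the rational function $\alpha\mapsto-q_x\omega^f(x)$ has nonnegative imaginary part on the upper half plane. Its poles are negative, so it is increasing and concave for $\alpha\ge0$. Hence $|\omega^f(x)-\omega(x)|\le c_0\alpha$. If $c_0$ is small and $r\le1+A$, the right hand side of \eqref{comp} is therefore at most $1/2$. Also, $\M$ cannot reach zero while the $\phi_x$ are bounded, since the $\omega^f(x)$ are its logarithmic derivatives. By continuity in $r$, the conditions hold for $r=1+A$.

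Let $P(v)$ be $\M(z+f)$ written in the variables $v_x=q_xf_x/\eta(x)$. We have shown that $P(\alpha,\dots,\alpha)>0$ for $0\le\alpha\le1$. Exchanging the two charges gives the same for $-1\le\alpha\le0$. For real $v$, stability implies that the roots of $\alpha\mapsto P(v+(\alpha,\dots,\alpha))$ are real and monotone in each $v_x$. So they differ from the roots at $v=0$ by at most $\max|v_x|$, and $P>0$ on the open cube $(-1,1)^U$.

Substitute $v_x=(u_x-1)/(u_x+1)$ and clear denominators. The result is a stable polynomial whose coefficients are the values of $P$ at the corners of the cube, hence nonnegative. The homogenization of such a polynomial is stable \cite[Theorem 4.5]{BBL}. Being homogeneous, it is also nonzero when all its variables have positive real part. Thus $P(v)\ne0$ when all $|v_x|<1$.
\end{proof}

Finally we need an analog of the inequalities of Messager and Miracle-Sol\'e \cite{MM}. By a \emph{mirror} we mean an involution $u\mapsto\bar u$ of the graph which preserves charges, edge weights and activities, and whose fixed vertices separate two sides that it exchanges. Write $\la\prod_{u\in S}\sigma_u\ra=\M_S/\M$, and extend this by linearity.

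\begin{lemma}\label{mirror}
Let $z$ be positive. Let $u_1,\dots,u_n$ be distinct vertices on one side of a mirror, where $u_3,\dots,u_n$ are also allowed to be fixed. Then
\[
-q_{u_1}q_{u_2}\Bigl\la(\sigma_{u_1}-\sigma_{\bar u_1})(\sigma_{u_2}-\sigma_{\bar u_2})\prod_{j\ge3}(\sigma_{u_j}+\sigma_{\bar u_j})\Bigr\ra\ge0 .
\]
\end{lemma}

\begin{proof}
Expand the product. In each contributing matching, superimpose the dimers on one side with the reflections of those on the other. The component of $u_1$ is a path, possibly of length zero, with one end at $u_1$. Exchanging the two sides along this path preserves the weight. It reverses the sign, unless the other end is $u_2$. In that case the two monomers are removed from the same side exactly when the path has odd length, so the sign is $-q_{u_1}q_{u_2}$.
\end{proof}

\section{The transfer matrix, and a priori bounds}

Say that a vertical edge carries a particle if its lower end is negative and it is a dimer, or its lower end is positive and it is not a dimer. The particle number is unchanged across a vertex covered by a vertical dimer. Any other vertex $(x,k)$ of charge $\pm1$ acts as $a_x^\pm=(X_x\pm iY_x)/2$. Therefore the transfer matrix of two consecutive layers is $1-\epsilon H+O(\epsilon^2)$, with $H$ given by \eqref{ham}. By the Perron--Frobenius theorem $H$ has a unique ground state $\Omega$. For $t_1\le\dots\le t_n$ we obtain, after normalizing $H\Omega=0$,
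\begin{equation}\label{op}
\omega(\xi_1^{q_1},\dots,\xi_n^{q_n})=\la\Omega,a^{q_n}_{x_n}e^{-(t_n-t_{n-1})H}\cdots e^{-(t_2-t_1)H}a^{q_1}_{x_1}\Omega\ra .
\end{equation}
We write this as $\la a^{q_1}(\xi_1)\cdots a^{q_n}(\xi_n)\ra$. Products are always ordered by height, and semicolons denote cumulants. Integrals over $\Z^d\times\R$ are sums over $x$ and integrals over $t$. We put $Y(f)=\int f(\xi)Y(\xi)\,d\xi$, and denote by $\Lambda_R$ the part of $\Z^d\times\R$ in $[-R,R]^{d+1}$.

For $h>0$ the limit $L\to\infty$ exists, and it is the same for free and for periodic boundary conditions. Indeed, this holds for large $h$ by perturbation theory \cite{Y}. It extends to all $h>0$ by Vitali's theorem, because by \cite{HL} each ratio $\M_{S\cup\{x\}}/\M_S$ has positive real part when $\operatorname{Re}h>0$.

As $h\downarrow0$ along a suitable sequence, the states converge to a translation invariant ground state, and \eqref{op} holds in its Hilbert space. (The correlations \eqref{op} are Poisson integrals of real time correlations, which depend continuously on the state and on $h$.) This state has the symmetries of $\Z^d$, and is invariant under exchanging $a^+$ with $a^-$. The inequalities of Section 2 pass to all these limits. We use three known results.

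\medskip\noindent
\emph{Long range order and the infrared bound} \cite{DLS,KLS,KT}. Let $\mu(h)$ be the value of $\la X\ra$ in the field $h$. For $d\ge2$, the limit $\mu=\mu(0+)$ is positive. We set $m=\mu/2=\la a^\pm\ra$. Moreover $\nu=\nu_p(dE)\,dp/(2\pi)^d$, where $p\in[-\pi,\pi]^d$ and
\begin{equation}\label{ir}
\int E^{-1}\nu_p(dE)\le C|p|^{-2},\qquad\int E\,\nu_p(dE)\le C .
\end{equation}
The second inequality is the usual bound on a double commutator. It also holds with $X$ in place of $Y$.

\medskip\noindent
\emph{Ginibre's inequalities} \cite{BLU}. Suppose the field $h$ is a nonnegative function of $\xi$. When it increases, expectations of products of $X$'s increase and expectations of products of $Y$'s decrease. The standard proof allows the field to depend on the height: for two copies of the system, the operators $X\pm X'$, $Y+Y'$ and $Y'-Y$ have nonnegative entries in a common basis, and one expands in them. In particular the one- and two-point functions converge as $h\downarrow0$.

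\medskip\noindent
\emph{The Lieb--Robinson bound} \cite{LR}. There is $v>0$ such that, for local operators $A$ and $B$,
\begin{equation}\label{lr}
\bigl\|[e^{isH}A_xe^{-isH},B]\bigr\|\le C_{A,B}\,e^{v|s|-|x|},
\end{equation}
where $A_x$ is the translate of $A$ by $x$.

\medskip
Let $G^X(\xi)=\la X(0);X(\xi)\ra$. For two monomers separated by $\xi$, the function $g$ of Section 2 becomes
\begin{equation}\label{gG}
g=\tfrac14\bigl(G(\xi)-q_1q_2\,G^X(\xi)\bigr).
\end{equation}
By Lemma \ref{three}(a) and Ginibre's inequalities, $0\le G^X\le G$. With $k=(p,k_0)$, the bounds \eqref{ir} give
\begin{equation}\label{ir2}
0\le\hat G(k)=\int\frac{2E}{E^2+k_0^2}\,\nu_p(dE)\le\frac C{|k|^2}.
\end{equation}
They also give $\int e^{-E|t|}\nu_p(dE)\le C\min(|p|^{-1},|t|^{-1}|p|^{-2})$. Consequently $G$ tends to zero at infinity, and
\begin{equation}\label{sum}
\int_{\xi+\Lambda_R}G\le CR^2\quad(R\ge1),\qquad G(x,t)\le C\gamma(t),\quad\text{where }\gamma(t):=\frac{\log(2+|t|)}{1+|t|}.
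\end{equation}

For a pair $f=(f^+,f^-)$ of bounded, piecewise continuous, compactly supported complex functions, put
\[
W(f)=\bigl\la e^{a^+(f^+)+a^-(f^-)}\bigr\ra,\qquad\|f\|=\sup_\xi\int G(\xi-\xi')\bigl(|f^+(\xi')|+|f^-(\xi')|\bigr)d\xi'.
\]
Let $\la\cdot\ra_f$ be the expectation with this exponential inserted, divided by $W(f)$. In the dimer model this amounts to adding $\epsilon f^\pm$ to the activities of the monomers of charge $\pm1$. A single function $s$ stands for the pair $(s,s)$, that is, for adding $s$ to the field. Since $H\ge0$,
\begin{equation}\label{triv}
|W(f)|\le\exp\int\bigl(|f^+|+|f^-|\bigr).
\end{equation}

\begin{proposition}\label{analytic}
There is $c_1>0$ such that $W(f)\ne0$ and $|\la a^\pm(\xi)\ra_f|\le C$ for all $\xi$, whenever $\|f\|\le2c_1$. Consequently, for $\|f\|\le c_1$, the derivative of $\la a^\pm(\xi)\ra_f$ in the directions $f_1,\dots,f_j$ is at most $C_j\|f_1\|\cdots\|f_j\|$ in absolute value.
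\end{proposition}

\begin{proof}
Work on a finite torus far along the limit \eqref{def}. Cover $\xi$ and the support of $f$ by disjoint vertical edges. On each, let $\eta$ be slightly larger than $2\epsilon(|f^+|+|f^-|)$, and add $c_0/8$ to $\eta$ on the edge at $\xi$. By \eqref{gG}, Lemma \ref{gap} applies if $c_1$ is small. By Hurwitz's theorem, $W(f)\ne0$ and $1+t\la a^\pm(\xi)\ra_f\ne0$ for all $|t|<c_0/8$. This proves the first statement. The second follows from Cauchy's estimates.
\end{proof}

\section{Existence of the scaling limit}

Put $\Gamma_R(k)=R^{-2}\hat G(k/R)$. Subsequential limits exist by \eqref{ir2}. To see that there is only one, we sum a commutator over tilted spacelike hyperplanes.

\begin{proposition}\label{limit}
As $R\to\infty$, $\Gamma_R$ converges weakly to a function $\Gamma$ which is homogeneous of degree $-2$ and satisfies $0\le\Gamma(k)\le C|k|^{-2}$.
\end{proposition}

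\begin{proof}
Define
\[
D(x,s)=\int2E\cos(Es)\,e^{ip\cdot x}\,d\nu=i\,\partial_s\la\Omega,[e^{isH}Y_xe^{-isH},Y_0]\Omega\ra .
\]
This is a positive definite function on $\Z^d\times\R$. By \eqref{lr}, $|D(x,s)|\le Ce^{v|s|-|x|}$. By \eqref{ir}, its Fourier transform $\hat D(p,s)$ in $x$ is bounded. Consider the distributions
\[
D_R:\ \phi\mapsto\int\sum_xD(x,Rs)\,\phi(x/R,s)\,ds .
\]
Their partial Fourier transforms $\hat D_R(p,s)=\hat D(p/R,Rs)$ are bounded, so weak-$*$ subsequential limits $D_\infty$ exist. Each is supported in the cone $|x|\le v|s|$. Hence for almost every $s$, the bounded function $\hat D_\infty(\cdot,s)$ is entire of exponential type at most $v|s|$. By Bernstein's inequality, the moments $M_\beta(s)=\int x^\beta D_\infty(x,s)\,dx$ satisfy
\begin{equation}\label{bern}
|M_\beta(s)|\le C(v|s|)^{|\beta|}.
\end{equation}
These moments determine $D_\infty$.

For $\alpha\in\R^d$ with $|\alpha|\le1/(2v)$, the series $\Phi_\alpha(s)=\sum_xD(x,s+\alpha\cdot x)$ converges absolutely and locally uniformly. A shear preserves positive definiteness, and so does summation over $x$. By Bochner's theorem, $\Phi_\alpha$ is the Fourier transform of a finite measure. Let $w(\alpha)$ be the mass of this measure at $0$. Then for $\psi\in C_c^\infty(\R)$,
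\[
\int\sum_xD(x,Rs)\,\psi(s-\alpha\cdot x/R)\,ds=\int\Phi_\alpha(Rs)\psi(s)\,ds\longrightarrow w(\alpha)\int\psi .
\]
On the left, the terms with $|x|/R$ larger than a suitable constant contribute an exponentially small amount. Therefore every subsequential limit satisfies
\begin{equation}\label{radon}
\la D_\infty,\psi(s-\alpha\cdot x)\ra=w(\alpha)\int\psi .
\end{equation}

Let $M_\beta'$ be the moments of the difference of two such limits. Differentiating \eqref{radon} at $\alpha=0$ gives $\int M'_\beta\,\psi^{(|\beta|)}=0$ for all $\psi$. So $M'_\beta$ is a polynomial of degree less than $|\beta|$, and by \eqref{bern} it vanishes. Thus $D_R$ converges. Finally,
\[
\Gamma_R(p,k_0)=\frac1{|k_0|}\int_0^\infty e^{-|k_0|s}\hat D_R(p,s)\,ds .
\]
Together with \eqref{ir2}, this shows that $\Gamma_R$ converges. The limit is homogeneous because $\Gamma_{\lambda R}(k)=\lambda^{-2}\Gamma_R(k/\lambda)$.
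\end{proof}

\section{The scaling limit is not zero}

We will bound $\Gamma$ from below by the uncertainty principle. This requires an upper bound on density fluctuations, which comes from the following lemma.

\begin{lemma}\label{local}
The nonnegative function $B(u)=\la Z(0,u)Z(0,0)\ra$ is integrable.
\end{lemma}

\begin{proof}
All monomers in this proof lie on the vertical line through the origin. Write $a(t)$, $b(t)$ and $Z(t)$ for $a^+(0,t)$, $a^-(0,t)$ and $Z(0,t)$, and put $J(u)=\la Z(u)a(0)\ra$. We apply Lemma \ref{mirror} twice, for the horizontal mirror at height $u>0$. By symmetry, a factor $a(0)-a(2u)$ in that lemma can be replaced by $2a(0)$.

First, we have
\[
\bigl\la a(0)\,[a(u+\delta)-a(u-\delta)]\,b(u)\,[b(\delta)+b(2u-\delta)]\bigr\ra\ge0 .
\]
Let $\delta\downarrow0$, and use $[a^+,a^-]=Z$, $a^-a^+=(1-Z)/2$ and $\la Z\ra=0$. We get $B(u)\le2\la b(2u)Z(u)a(0)\ra$. Expanding in cumulants, and using Lemma \ref{cum} and \eqref{sum}, we obtain
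\begin{equation}\label{BJ}
B(u)\le4mJ(u)+C\gamma(u)^{3/2}.
\end{equation}

Second, let $F(u,u')=\la a(0)a(u)b(u')\ra$. For $0<s<u$,
\[
\bigl\la a(0)\,[a(u+\delta)-a(u-\delta)]\,[b(u+s)+b(u-s)]\bigr\ra\ge0,
\]
so $\partial_1F(u,u+s)+\partial_1F(u,u-s)\ge0$. In terms of $F_\pm(u,s)=F(u,u+s)\pm F(u,u-s)$, this reads $\partial_sF_-\le\partial_uF_+$. Since $F_-(u,0+)=-J(u)$, it follows that for $0<\ell<u$,
\begin{equation}\label{tele}
J(u)\le-F_-(u,\ell)+\partial_u\int_0^\ell F_+(u,s)\,ds .
\end{equation}
Take $R\le u\le2R$ and $s\le\ell=\sqrt R$, and put $g_0(t)=\la a(0);b(t)\ra$. Expanding in cumulants and using Lemma \ref{three}(b), we find
\begin{align*}
F_+(u,s)&=2m\la a(0)b(s)\ra+O(\gamma(R)),\\
F_-(u,\ell)&=m\bigl(g_0(u+\ell)-g_0(u-\ell)\bigr)+O\bigl(\gamma(R)\gamma(\ell)^{1/2}\bigr).
\end{align*}
Integrate \eqref{tele} over $u$. The main terms telescope, and we obtain
\[
\int_R^{2R}J\le C\ell\gamma(R)+CR\gamma(R)\gamma(\ell)^{1/2}\le CR^{-1/5}.
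\]
By \eqref{BJ} this proves the Lemma.
\end{proof}

\begin{proposition}\label{nonzero}
The function $\Gamma$ is not almost everywhere zero.
\end{proposition}

\begin{proof}
By Lemma \ref{local}, $\beta(x)=\int\la Z(x,t)Z(0,0)\ra\,dt$ is a bounded positive definite function on $\Z^d$. Fix a real summable function $f'$ on $\Z^{d-1}$, and put $b_n=\sum_{y,y'}f'(y)f'(y')\beta(n,y-y')$.

The Hamiltonian is reflection positive across the plane $x_1=1/2$ \cite{DLS}, in a basis where $X$ and $Y$ are real and $Z$ is imaginary. So the matrix $(-b_{i+j+1})_{i,j\ge0}$ is positive semidefinite. It follows that $b_n=-\int\lambda^{n-1}\rho(d\lambda)$ for $n\ge1$, with $\rho$ a positive measure on $[-1,1]$. For $|\lambda|<1$,
\[
\sum_{n\ge1}\lambda^{n-1}\cos np=\frac{\cos p-\lambda}{1-2\lambda\cos p+\lambda^2}
\]
is increasing in $\cos p$. Thus for $0<r<1$ the nonnegative function $\sum_nr^{|n|}b_ne^{inp}$ increases on $[0,\pi]$. Its mean is $b_0$, so it is at most $2b_0$ for $|p|\le\pi/2$.

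Let $f(x)=\prod_j\phi(x_j/R)$, where $\phi\ne0$ is a real Schwartz function with $\hat\phi$ compactly supported. Let $r\uparrow1$ in the preceding bound, and apply it in each coordinate in turn. For large $R$ we get
\[
\sum_{x,y}f(x)f(y)\beta(x-y)\le2^d\beta(0)\sum_xf(x)^2\le CR^d .
\]
Put $Z_f=\sum f(x)Z_x$ and $Y_f=\sum f(x)Y_x$. The left hand side above is $2\la Z_f\Omega,H^{-1}Z_f\Omega\ra$. At $h=0$ each term of $H$ commutes with $\sum Z_x$, so
\[
\la Z_f\Omega,HZ_f\Omega\ra=\tfrac12\la[Z_f,[H,Z_f]]\ra\le C\sum|\nabla f|^2\le CR^{d-2}.
\]
By the Cauchy--Schwarz inequality, $\|Z_f\Omega\|^2\le CR^{d-1}$. Since $[Y_f,Z_f]=2i\sum f(x)^2X_x$, we have $\|Y_f\Omega\|\,\|Z_f\Omega\|\ge\mu\sum f(x)^2$. Hence $R^{-d-1}\|Y_f\Omega\|^2$ is bounded away from zero. By Proposition \ref{limit} and \eqref{ir2}, this quantity converges to $(2\pi)^{-d-1}\int\prod_j|\hat\phi(p_j)|^2\,\Gamma(k)\,dk$.
\end{proof}

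\section{The two ends of a long path}

Fix a continuous compactly supported function $\chi\ge0$ on $\R^{d+1}$, not identically zero, and a continuous function $\theta$ with $|\theta|\le1$. Put
\[
s(\xi)=R^{-2}\chi(\xi/R),\qquad f(\xi)=\theta(\xi/R)s(\xi),\qquad N=R^{d-1}.
\]
Then $\int s$ is of order $N$, and $\|s\|\le C$ by \eqref{sum}. Choose $\tau_0>0$ with $\tau_0\|s\|\le c_1$ for all $R\ge1$. We study the system in the field $h+\tau s$, for $0<\tau\le\tau_0$.

We use the loop representation of T\'oth, Aizenman--Nachtergaele and Ueltschi (see \cite{U}). For each $R$ we work on a finite space-time torus with $h>0$. We take it so far along the limit that the correlations used below differ from their limiting values by at most $R^{-10d}$, and we omit these errors.

On each pair of adjacent vertical lines place two kinds of \emph{links}, crosses and bars, by Poisson processes of rate $1/2$. A cross joins the lower half of each line to the upper half of the other. A bar joins the two lower halves to each other, and the two upper halves to each other. On each line place \emph{cuts} at rate $h+\tau s$. The lines decompose into components, which are \emph{closed loops} and \emph{open paths} ending at cuts. Let $\PP$ be the Poisson law reweighted by $2^{\text{number of components}}$.

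In a basis where $Y$ is diagonal and $X$ flips the spin, the two links are matrices with sum $1+X_xX_y+Y_xY_y$, and a cut is $1+X_x$. Thus $Y$ is represented by independent uniform signs on the components, and for bounded $\phi$,
\begin{equation}\label{Xgen}
\la e^{X(\phi)}\ra_{\tau s}=\E\Bigl[e^{\phi(\mathcal O)}\prod_{\mathcal C\text{ closed}}\cosh\phi(\mathcal C)\Bigr].
\end{equation}
Here $\mathcal O$ is the union of the open paths, and $\phi(A)=\int_A\phi$. Correlations of monomers are at most $1$. By Ginibre's inequalities, uniformly in $\xi$ and $\tau$,
\begin{equation}\label{open}
\PP(\xi\in\mathcal O)=\la X(\xi)\ra_{\tau s}=\mu+o(1).
\end{equation}
Write $\xi\leftrightarrow\xi'$ if the two points are on the same component. By Lemma \ref{three}(a) and Ginibre's inequalities,
\begin{equation}\label{same}
\Cov(\one_{\xi\in\mathcal O},\one_{\xi'\in\mathcal O})\le\la X(\xi);X(\xi')\ra_{\tau s}\le\la Y(\xi)Y(\xi')\ra_{\tau s}=\PP(\xi\leftrightarrow\xi')\le G(\xi-\xi').
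\end{equation}

For $\xi\in\mathcal O$, let $\lambda_+(\xi)$ and $\lambda_-(\xi)$ be the integrals of $f$ over the parts of its path that leave $\xi$ upward and downward. Set $\lambda_\pm=0$ on closed loops. Let $F(\xi)=f(\mathcal C)$, where $\mathcal C$ is the component of $\xi$. The goal of this section is to show that the two halves of a path are uncorrelated.

\begin{proposition}\label{ends}
For fixed $\tau\in(0,\tau_0]$,
\[
\lim_{R\to\infty}\frac1N\int s(\xi)\Bigl\{4\,\E[\lambda_+(\xi)\lambda_-(\xi)]-\frac1\mu\bigl(\E F(\xi)\bigr)^2\Bigr\}d\xi=0 .
\]
\end{proposition}

We begin with some bounds. Adding a link at most doubles the weight, so the links are dominated by a Poisson process. Adding a cut never lowers the weight, so given the links, the cuts dominate a Poisson process of rate $\tau s$. Since $|f|\le s$, the variables $\lambda_\pm(\xi)$ and $F(\xi)$ have exponential tails, uniformly in $R$ and $\xi$.

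Let $V=\sum_{\mathcal C}f(\mathcal C)^2$. The fourth cumulant of $Y(f)$ equals $3\Var V-2\,\E\sum_{\mathcal C}f(\mathcal C)^4$, and it is $O(N)$ by Proposition \ref{analytic}. As $\sum_{\mathcal C} f(\mathcal C)^4\le\int s|F|^3$, we obtain
\begin{equation}\label{varV}
\Var V\le CN,
\end{equation}
uniformly for $\tau$ bounded away from $0$.

We will often use the following observation. In a box which is at least five lines wide, \emph{any two of the strands entering the box can be joined to each other by a choice of the links inside it, and such choices have positive probability}. Indeed, start with no interior links. Crosses placed in quick succession carry the two strands to adjacent lines near the center. A bar then joins them, after another bar has reversed one of them if necessary.

From now on we center the configuration at a random point $\zeta$ with density proportional to $s$. An \emph{excursion} from a box is a piece of a component that leaves the box and returns to it.

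\begin{lemma}\label{exc}
For each fixed $\ell$, the probability that some excursion from $\zeta+\Lambda_\ell$ leaves $\zeta+\Lambda_n$ tends to $0$ as $R\to\infty$ and then $n\to\infty$.
\end{lemma}

\begin{proof}
Let $\Lambda$ be a box of side $O(R)$ containing the support of $s$ well inside it. Apply Jensen's inequality to \eqref{Xgen} with $\phi=\delta\one_\Lambda$. By \eqref{open} and Ginibre's inequalities,
\[
\delta(\mu-o(1))|\Lambda|+\E\sum_{\mathcal C\text{ closed}}\log\cosh(\delta|\mathcal C\cap\Lambda|)\le\log\la e^{X(\phi)}\ra_{\tau s}\le\delta(\mu(2\delta)+o(1))|\Lambda| .
\]
So the expected fraction of $\Lambda$ on closed loops with $|\mathcal C\cap\Lambda|\ge2/\delta$ is at most $2(\mu(2\delta)-\mu)+o(1)$. This is small for small $\delta$. Since the links are dominated by a Poisson process, a loop that travels far is long with high probability. Hence the probability that a closed loop meets $\zeta+\Lambda_\ell$ and leaves $\zeta+\Lambda_n$ tends to $0$.

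An excursion becomes part of a closed loop when its two ends are joined inside the box. The conditional probability of this, given the exterior, is bounded below in terms of the number and the spacing of the links crossing the boundary of the box. These quantities are tight, and the Lemma follows.
\end{proof}

\begin{lemma}\label{self}
Let $F_\ell$ be the average of $F$ over $\zeta+\Lambda_\ell$. Then $\E\Var(F_\ell\mid\zeta)\to0$ as $R\to\infty$ and then $\ell\to\infty$.
\end{lemma}

\begin{proof}
Averaging over the signs of the components gives
\[
\la Y(\xi);Y(\xi');Y(f);Y(f)\ra_{\tau s}=2\Cov(F(\xi),F(\xi'))+\Cov(\one_{\xi\leftrightarrow\xi'},V)-2\,\E[\one_{\xi\leftrightarrow\xi'}F(\xi)^2].
\]
Average this over $\xi,\xi'\in\zeta+\Lambda_\ell$ and then over $\zeta$. The normalized indicator of $\Lambda_\ell$ has norm $O(\ell^{1-d})$. So the left hand side is $O(\ell^{1-d})$, by Proposition \ref{analytic}. The last term is $O(\ell^{(1-d)/2})$, by \eqref{same}, \eqref{sum} and the Cauchy--Schwarz inequality.

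The middle term is $\Cov(U,V)/\int s$. Here $U$ is the conditional expectation, given the components, of $\int s(\zeta)Y_\ell(\zeta)^2d\zeta$, and $Y_\ell(\zeta)$ is the average of $Y$ over $\zeta+\Lambda_\ell$. By Lemma \ref{cum} and \eqref{same},
\[
|\la Y(\xi_1)Y(\xi_2);Y(\xi_3)Y(\xi_4)\ra_{\tau s}|\le C\sqrt{G(\xi_1-\xi_2)}\,G_*+CG_*^2,
\]
where $G_*=\sum_{i\le2<j}G(\xi_i-\xi_j)$. Since $G$ tends to zero at infinity, \eqref{sum} gives $\int_{\Lambda_R}G^2=o(R^2)$. Therefore $\Var U\le CN(\ell^{(1-d)/2}+o(1))$. By \eqref{varV}, the middle term tends to zero too.
\end{proof}

The argument that follows is in the spirit of the indistinguishability theorem of Lyons and Schramm \cite{LS}, and of the modification of infinite double dimer paths in \cite{CSW}.

\begin{proof}[Proof of Proposition \ref{ends}]
Take a subsequential limit in law of $\zeta/R$, of the links seen from $\zeta$, and of the functions $\lambda_\pm$. The limit is translation invariant and has no cuts. Its components are finite loops and bi-infinite paths.

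By Lemma \ref{exc}, a point is on an infinite path exactly when it was on an open path before the limit. Moreover, the way in which the exterior of a box connects the strands entering it is read off from the limiting configuration. As $f\to0$ uniformly, $\lambda_\pm(\xi)$ depends only on the \emph{end} (the tail of a half of an infinite path) reached from $\xi$ in the given direction. We call it the \emph{label} of that end.

The number of open paths does not depend on the links. So in the limit, given the exterior of a box and the labels of all ends, the links inside have density proportional to $2^{\text{number of finite loops meeting the box}}$. In particular, almost sure properties persist under almost every modification inside a box, and any two ends can be joined by such a modification.

Condition on the $\sigma$-field of translation invariant events. By \eqref{open} and \eqref{same}, the infinite paths have total density $\mu$, and each of them has density zero. So there are infinitely many. Let $\overline\lambda$ and $\overline{\lambda\lambda}$ be the conditional means of $(\lambda_++\lambda_-)/2$ and of $\lambda_+\lambda_-$ at a point of an infinite path. The spatial average of $F$ is then $2\mu\overline\lambda$. By Proposition \ref{analytic} and translation invariance, $\E F(\xi)=\la Y(\xi)Y(f)\ra_{\tau s}$ changes by $o(1)$ when $\xi$ moves by $o(R)$. So by Lemma \ref{self}, $2\mu\overline\lambda$ is the limit of $\E[F(\zeta)\mid\zeta]$. It remains to show that
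\begin{equation}\label{goal}
\overline{\lambda\lambda}=\overline\lambda^{\,2}.
\end{equation}

\emph{Step 1: distinct ends rarely meet.} Moving along components at unit speed preserves Lebesgue measure on directed points. By mass transport, the configuration seen from a moving point is therefore a stationary process. Parametrize a path by length $r$, and fix a distance $\ell$. Let $\Theta(r)$ be the supremum of $|r'-r|$ over the points $r'$ of the path within distance $\ell$ of the point $r$. This process is finite and stationary, so $\{r>0:\Theta(r)\ge r\}$ has density zero. Thus the forward end of a path spends a zero fraction of its length near the backward end. Since any two ends can be joined, the same holds for any two distinct ends.

\emph{Step 2: all ends see the same surroundings.} Call a link a \emph{junction} if its two strands lie on different infinite paths. Attach to each passage through a junction a bounded number $\varphi$. It may depend on the kind of link, on the way it is traversed, and on the labels of the \emph{other} path. By the ergodic theorem, $\varphi$ has an average $A_\varphi(\alpha)$ per unit length along each end $\alpha$, traversed outward. Forward and backward ergodic averages agree. So if $\varphi'$ is $\varphi$ with the traversal reversed, then $A_\varphi(\alpha)=A_{\varphi'}(\beta)$ for the two ends $\alpha,\beta$ of a path.

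A modification inside a box affects the components and the labels only on a bounded set and along finitely many ends. The passages of $\alpha$ next to itself are junctions neither before nor after. By Step 1, the modification does not change $A_\varphi(\alpha)$. Hence $A_\varphi(\alpha)=A_{\varphi'}(\beta)$ for \emph{all} distinct ends $\alpha,\beta$. There are more than two ends, so $A_\varphi$ is the same for all of them, and is translation invariant.

The labels of a path are constant along it. Consequently, the intensity per unit volume of $\varphi$ times a function of the path's own labels factors: it is the intensity of $\varphi$ times the mean of that function at a uniformly directed point of an infinite path. By truncation this extends to the labels themselves.

\emph{Step 3: exchanging a cross and a bar.} At a link between the lines $x$ and $x+e_i$, let $\lambda_1,\lambda_2$ be the labels reached along the upper and lower half of the first line, and $\lambda_3,\lambda_4$ those reached along the upper and lower half of the second. Let $\kappa[\cdot]$ denote the intensity of crosses that are junctions, weighted by the quantity in brackets. Turning such a cross into a bar gives a junction with the same four labels and the same weight. So $\kappa$ also describes the bars that are junctions.

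We have $\kappa[1]>0$. Indeed, some two infinite paths are separated only by a finite chain of finite loops. Adding links, we can merge these loops into one of the paths and then create a junction.

At a cross, $\lambda_1$ and $\lambda_4$ are the labels of one path. By Step 2, $\kappa[\lambda_1\lambda_4]=\kappa[1]\,\overline{\lambda\lambda}$ and $\kappa[\lambda_4]=\kappa[1]\,\overline\lambda$. At a bar they belong to different paths, so Step 2 gives $\kappa[\lambda_1\lambda_4]=\overline\lambda\,\kappa[\lambda_4]$. This proves \eqref{goal}.
\end{proof}

\section{A resolvent identity}

\begin{proposition}\label{positive}
The function $\Gamma/(1+\Gamma)$ is the Fourier transform of a positive measure.
\end{proposition}

\begin{proof}
We keep the notation of Section 6. By Proposition \ref{analytic}, the functions $\xi/R\mapsto\la Y(\xi)Y(f)\ra_{\tau s}$ are uniformly bounded and asymptotically equicontinuous, and they are analytic in $|\tau|\le\tau_0$. Along a subsequence they converge, for all $\theta$, to functions $K_\tau\theta$. For real $\tau\in[0,\tau_0]$, the operator $K_\tau$ is symmetric on $L^2(\chi)$. It is bounded in the supremum norm, and so also on $L^2(\chi)$. By Proposition \ref{limit}, $K_0\theta=\Gamma(\chi\theta)$, where $\Gamma$ acts as a Fourier multiplier. Furthermore,
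\[
N^{-1}\E V=N^{-1}\la Y(f)^2\ra_{\tau s}\longrightarrow\int\chi\,\theta\,K_\tau\theta .
\]

A new cut at a point of an open path doubles the weight and lowers $V$ by $2\lambda_+\lambda_-$. A new cut on a closed loop changes neither. Therefore
\begin{equation}\label{deriv}
\frac d{d\tau}\E V=\Cov(s(\mathcal O),V)-4\int s(\xi)\,\E[\lambda_+(\xi)\lambda_-(\xi)]\,d\xi .
\end{equation}
By \eqref{Xgen}, $\Var s(\mathcal O)\le\la X(s);X(s)\ra_{\tau s}=\frac d{d\tau}\la X(s)\ra_{\tau s}$. So \eqref{open} gives $\int_0^{\tau_0}\Var s(\mathcal O)\,d\tau=o(N)$.

Divide \eqref{deriv} by $N$ and integrate over a compact subinterval of $(0,\tau_0]$. By \eqref{varV} the covariance does not contribute in the limit. Proposition \ref{ends} then gives
\[
\frac d{d\tau}\int\chi\,\theta\,K_\tau\theta=-\frac1\mu\int\chi\,(K_\tau\theta)^2 .
\]
Thus $K_\tau'=-K_\tau^2/\mu$. Since $K_\tau$ is analytic at $\tau=0$, it follows that $K_\tau=K_0(1+\tau K_0/\mu)^{-1}$. Let $f'$ be defined from a second function $\theta'$ as $f$ was from $\theta$. For $0\le\tau\le\tau_0$ we have proved that
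\begin{equation}\label{res}
\lim_{R\to\infty}\frac1N\la Y(f)Y(f')\ra_{\tau s}=\Bigl(\Gamma^{1/2}\chi\theta',\ \bigl(1+\tfrac\tau\mu\Gamma^{1/2}\chi\Gamma^{1/2}\bigr)^{-1}\Gamma^{1/2}\chi\theta\Bigr)_{L^2}.
\end{equation}

This extends to all $\tau>0$. Indeed, put $\phi=tf+t'f'$, and consider $N^{-1}\log W(\tau s-i\phi,\tau s+i\phi)$ on the convex domain $|t|+|t'|<\operatorname{Re}\tau$. These functions are analytic by the Heilmann--Lieb theorem. Their real parts are locally bounded above by \eqref{triv}, and they are bounded at $t=t'=0$ for real $\tau$. So they are locally bounded, and Vitali's theorem applies to their derivatives in $t$ and $t'$.

Now take $\tau=\mu$. Let $\theta,\theta'\ge0$ have compact support, and let $\chi=1$ on these supports. The left hand side of \eqref{res} is nonnegative by \eqref{same}. Let $\chi$ increase to $1$. By monotone convergence of quadratic forms, $(1+\Gamma^{1/2}\chi\Gamma^{1/2})^{-1}$ converges strongly to $(1+\Gamma)^{-1}$. Also $\Gamma^{1/2}\theta$ and $\Gamma^{1/2}\theta'$ are in $L^2$, because $d+1\ge3$. Hence $(\theta',\Gamma(1+\Gamma)^{-1}\theta)\ge0$, which is the assertion.
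\end{proof}

\begin{proposition}\label{form}
There are $w,c>0$ such that $\Gamma(p,k_0)=w/(k_0^2+c^2|p|^2)$.
\end{proposition}

\begin{proof}
The function $\Psi=\Gamma/(1+\Gamma)$ is bounded, so the measure in Proposition \ref{positive} is finite. We may thus take $\Psi$ continuous, and $\Gamma$ continuous away from $0$. By Proposition \ref{nonzero} there is $k$ with $\Gamma(k)>0$. By homogeneity, $\Psi(0)=\lim_{\delta\to0}\Psi(\delta k)=1$. So the measure is a probability measure, and $\Gamma\ge1$ near $0$. By homogeneity again, $1-\Psi(k)\le1/\Gamma(k)\le C|k|^2$. The measure is symmetric, and this bound shows that it has finite second moments. Therefore
\[
\frac1{\Gamma(k)}=\lim_{\delta\to0}\frac{1-\Psi(\delta k)}{\delta^2}
\]
is a quadratic form. It is positive definite, because $\Gamma\le C|k|^{-2}$. It is invariant under changes of sign of the coordinates and under permutations of $p_1,\dots,p_d$. This proves the Proposition.
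\end{proof}

\section{The asymptotics of the correlation}

The inverse Fourier transform of $\Gamma$ is a positive multiple of $|\xi|_c^{1-d}$. Define $K$ by writing it as
\[
G_\infty(\xi)=4m^2K\,|\xi|_c^{1-d}.
\]

\begin{proposition}\label{pair}
Let $\xi_R/R\to(x,t)$ with $x\ne0$. For either value of $q_1q_2$, the function \eqref{gG} satisfies $R^{d-1}g(\xi_R)\to G_\infty(x,t)/4$.
\end{proposition}

\begin{proof}
Write $\xi_R=(x_R,t_R)$, and let $\phi\in C_c^\infty(\R^d)$. For $d\ge2$ the function $\hat\phi(p)|k|^{-2}$ is integrable on $\R^{d+1}$. So Proposition \ref{limit} and \eqref{ir2} give
\begin{equation}\label{slice}
R^{-1}\sum_y\phi(y/R)\,G(y,t_R)\longrightarrow\int\phi(y)G_\infty(y,t)\,dy .
\end{equation}
With the sign $(-1)^{y_1+\dots+y_d}$ inserted, the left hand side tends to $0$ by \eqref{ir2}.

Next we show that the same sum with $G^X$ in place of $G$ tends to $0$. By Proposition \ref{analytic} and \eqref{open}, the bounded analytic functions $\tau\mapsto\la X(0)\ra_{\tau s}$ converge to the constant $\mu$. Hence their derivatives at $0$, which are $\int sG^X$, tend to zero for every $\chi$. On the other hand, by the second bound in \eqref{ir} for $X$, the functions $u\mapsto R^{-1}\sum_y\phi(y/R)G^X(y,Ru)$ are uniformly Lipschitz. Since $G^X\ge0$, they tend to zero locally uniformly.

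Thus $R^{d-1}g(R\,\cdot,t_R)$ converges weakly to $G_\infty(\cdot,t)/4$, on each of the two parity classes of $\Z^d$. Now apply Lemma \ref{mirror} with $n=2$ to the mirrors $y_i=\text{const}$ and $y_i\pm y_j=\text{const}$. It gives
\[
g(y+\alpha,t_R)\le g(y,t_R)\qquad\text{if }\alpha\in\{\pm2e_i,\ \pm e_i\pm e_j\}\text{ and }\alpha\cdot y\ge0 .
\]
By symmetry we may assume $x_1\ge|x_j|$ for all $j$. The vectors $\alpha$ with $\alpha\cdot x>0$ include $2e_1$ and at least one of $e_1\pm e_j$ for each $j\ge2$. These form a basis of the even sublattice, and $g$ decreases along them throughout a ball of radius $\delta R$ about $x_R$, for small $\delta$.

So $g(\xi_R)$ lies between the averages of $g$, over the parity class of $x_R$, on two opposite parallelepipeds of size proportional to $\delta R$ with a corner at $x_R$. Let $R\to\infty$ and then $\delta\to0$, and use the continuity of $G_\infty$ at $(x,t)$.
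\end{proof}

\begin{proof}[Proof of Theorem \ref{xy}]
Adding the two cases of Proposition \ref{pair} gives the first statement. For continuous compactly supported $\phi$ and $t\ge0$, Propositions \ref{limit} and \ref{form} and \eqref{ir2} give
\[
R^{d-1}\int e^{-tRE}\phi(Rp)\,d\nu\longrightarrow\int\phi(p)\,\frac{w\,e^{ik_0t}}{k_0^2+c^2|p|^2}\,\frac{dk}{(2\pi)^{d+1}}=\int\phi(p)\,e^{-tc|p|}\frac{w}{2c|p|}\,\frac{dp}{(2\pi)^d}.
\]
The second statement follows by the continuity theorem for Laplace transforms.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Expand $\omega(\xi_1^{q_1},\dots,\xi_n^{q_n})$ in cumulants. The cumulant of one monomer is $m$. By Proposition \ref{pair}, the cumulant of monomers $i$ and $j$ is
\[
-q_iq_j\,g(\xi_i-\xi_j)=-\frac{m^2K\,q_iq_j}{|\xi_i-\xi_j|_c^{\,d-1}}+o(R^{1-d}).
\]
By Lemma \ref{cum}, every cumulant of three or more monomers is $O(R^{3(1-d)/2})$. Therefore
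\[
\omega(\xi_1^{q_1},\dots,\xi_n^{q_n})=m^n\Bigl(1-K\sum_{i<j}\frac{q_iq_j}{|\xi_i-\xi_j|_c^{\,d-1}}+o(R^{1-d})\Bigr),
\]
which is \eqref{coulomb}. The constants $m$, $c$ and $K$ are determined by the one- and two-point functions. So they do not depend on the sequence along which $h\downarrow0$.
\end{proof}

\begin{thebibliography}{HKMS}

\bibitem[BBL]{BBL} J. Borcea, P. Br\"and\'en and T. M. Liggett, Negative dependence and the geometry of polynomials, \emph{J. Amer. Math. Soc.} \textbf{22} (2009), 521--567.

\bibitem[BLU]{BLU} C. Benassi, B. Lees and D. Ueltschi, Correlation inequalities for the quantum XY model, \emph{J. Stat. Phys.} \textbf{164} (2016), 1157--1166.

\bibitem[C1]{C1} M. Ciucu, Rotational invariance of quadromer correlations on the hexagonal lattice, arXiv:math/0502492.

\bibitem[C2]{C2} M. Ciucu, The scaling limit of the correlation of holes on the triangular lattice with periodic boundary conditions, arXiv:math-ph/0501071.

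\bibitem[CSW]{CSW} N. Chandgotia, S. Sheffield and C. Wolfram, Large deviations for the 3D dimer model, arXiv:2304.08468.

\bibitem[D]{D} J. Dub\'edat, Dimers and families of Cauchy--Riemann operators I, \emph{J. Amer. Math. Soc.} \textbf{28} (2015), 1063--1167.

\bibitem[DLS]{DLS} F. J. Dyson, E. H. Lieb and B. Simon, Phase transitions in quantum spin systems with isotropic and nonisotropic interactions, \emph{J. Stat. Phys.} \textbf{18} (1978), 335--383.

\bibitem[FS]{FS} M. E. Fisher and J. Stephenson, Statistical mechanics of dimers on a plane lattice. II. Dimer correlations and monomers, \emph{Phys. Rev.} \textbf{132} (1963), 1411--1431.

\bibitem[HKMS]{HKMS} D. A. Huse, W. Krauth, R. Moessner and S. L. Sondhi, Coulomb and liquid dimer models in three dimensions, \emph{Phys. Rev. Lett.} \textbf{91} (2003), 167004.

\bibitem[HL]{HL} O. J. Heilmann and E. H. Lieb, Theory of monomer-dimer systems, \emph{Comm. Math. Phys.} \textbf{25} (1972), 190--232.

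\bibitem[KLS]{KLS} T. Kennedy, E. H. Lieb and B. S. Shastry, The XY model has long-range order for all spins and all dimensions greater than one, \emph{Phys. Rev. Lett.} \textbf{61} (1988), 2582--2584.

\bibitem[KT]{KT} T. Koma and H. Tasaki, Symmetry breaking in Heisenberg antiferromagnets, \emph{Comm. Math. Phys.} \textbf{158} (1993), 191--214.

\bibitem[KTW]{KTW} A. Klippel, L. Taggi and W. Wu, Dimer model and random lattice permutations with general weights, arXiv:2609.29671.

\bibitem[LR]{LR} E. H. Lieb and D. W. Robinson, The finite group velocity of quantum spin systems, \emph{Comm. Math. Phys.} \textbf{28} (1972), 251--257.

\bibitem[LS]{LS} R. Lyons and O. Schramm, Indistinguishability of percolation clusters, \emph{Ann. Probab.} \textbf{27} (1999), 1809--1836.

\bibitem[MM]{MM} A. Messager and S. Miracle-Sol\'e, Correlation functions and boundary conditions in the Ising ferromagnet, \emph{J. Stat. Phys.} \textbf{17} (1977), 245--262.

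\bibitem[Q]{Q} Z. Qiu, Universal rotational invariance of two-point functions in cubic lattice models: Ising, Potts and $O(N)$, arXiv:2611.35889.

\bibitem[T]{T} L. Taggi, Uniformly positive correlations in the dimer model and phase transition in lattice permutations on $\Z^d$, $d>2$, via reflection positivity, arXiv:1909.06558.

\bibitem[U]{U} D. Ueltschi, Random loop representations for quantum spin systems, \emph{J. Math. Phys.} \textbf{54} (2013), 083301.

\bibitem[Y]{Y} D. A. Yarotsky, Uniqueness of the ground state in weak perturbations of non-interacting gapped quantum lattice systems, \emph{J. Stat. Phys.} \textbf{118} (2005), 119--144.

\end{thebibliography}

\end{document}
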